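\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\baselineskip=16pt

\title[Linear subspaces beyond complete intersections]{Linear subspaces of projective varieties beyond complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset \PP^N$ be a complex projective variety of codimension $c$, cut out set-theoretically by any number of equations of degrees $d_1\geq d_2\geq\cdots$. When $X$ is a complete intersection, a classical dimension count guarantees that $X$ contains linear subspaces. We show that the same count, applied to the $c$ largest degrees, produces lines on every $X$: there is a line as soon as $\sum_{i\leq c}(d_i+1)\leq 2N-2$. If $X$ is normal or Cohen--Macaulay and $d_c\geq 5$, we prove the corresponding statement for subspaces of all dimensions: $X$ contains a $k$-plane as soon as $\sum_{i\leq c}\binom{d_i+k}{k}\leq (k+1)(N-k)$. Both bounds are sharp.
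\end{abstract}

\maketitle

\section{Introduction}

\subsection{Complete intersections}
We work over $\CC$. A form of degree $d$ imposes $\binom{d+k}{k}$ conditions on the $k$-planes in $\PP^N$. The $k$-planes lying on a complete intersection of type $(d_1,\ldots,d_c)$ are therefore expected to move in a family of dimension
\begin{equation}\label{delta}
\delta_k=(k+1)(N-k)-\sum_{i=1}^c\binom{d_i+k}{k}.
\end{equation}
The existence of these planes was studied by Predonzan \cite{P}, Barth and Van de Ven \cite{BV}, and Borcea \cite{Bo}, among others. In the form given by Debarre and Manivel \cite[Th\'eor\`eme 2.1]{DM}, the answer is as follows:
\begin{itemize}
\item[(i)] if $\delta_k\geq 0$ and $N-c\geq 2k$, every complete intersection of this type contains a $k$-plane;
\item[(ii)] if $\delta_k<0$, the general one contains none.
\end{itemize}
The proofs of (i) use that the equations move freely in a vector space. One finds planes on the general complete intersection, and then specializes.

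\subsection{Arbitrary varieties}
Most varieties need more equations than their codimension. Throughout the paper, $X\subset\PP^N$ is nonempty, of dimension $n$ and codimension $c\geq 1$, and
\begin{equation}\label{eqs}
X=\{F_1=\cdots=F_s=0\}\ \text{ as a set},\qquad \deg F_i=d_i,\qquad d_1\geq\cdots\geq d_s,
\end{equation}
for nonzero forms $F_i$. We have $s\geq c$, but $s$ may be much larger. The integer $\delta_k$ is still defined by \eqref{delta}, so it involves only the $c$ largest degrees.

Bertram, Ein and Lazarsfeld \cite{BEL} showed that these $c$ degrees control the regularity of a smooth variety cut out scheme-theoretically by the $F_i$. It is natural to ask whether they control its linear subspaces as well.

\begin{question}
Suppose every complete intersection of type $(d_1,\ldots,d_c)$ in $\PP^N$ contains a $k$-plane. Does $X$ contain a $k$-plane?
\end{question}

Specialization is of no help here. A complete intersection through $X$ has other components, and its planes may lie on those.

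Earlier results concern lines through a general point. Ionescu and Russo \cite{IR} proved that a smooth variety, cut out scheme-theoretically by the $F_i$, is covered by lines if
$$d_1+\cdots+d_c\leq N-1.$$
This is a step in their proof of Hartshorne's conjecture \cite{H2} for quadratic manifolds. Related criteria, also for singular varieties, are discussed in \cite{MMT}. The inequality above says that $\delta_1\geq n-1$. Arguments at a general point cannot do better, since the general complete intersection is not covered by $k$-planes when $\delta_k<n-k$. Our concern is the remaining range
$$0\leq\delta_k<n-k,$$
in which the planes are expected to pass only through special points of $X$.

\subsection{Lines}
For $k=1$, the answer to the Question is positive, with no assumption on $X$.

\begin{theorem}\label{t1}
Let $X\subset\PP^N$ be an algebraic set of codimension $c$, defined as in \eqref{eqs}. If
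$$\sum_{i=1}^c(d_i+1)\leq 2N-2,$$
then $X$ contains a line.
\end{theorem}

\begin{remark}
An $n$-dimensional variety in $\PP^N$ cut out by quadrics thus contains a line whenever $N\leq 3n-2$. The criterion of \cite{IR} applies when $N\leq 2n-1$. In $\PP^{3n-1}$, the intersection of $2n-1$ general quadrics contains no line.
\end{remark}

\begin{remark}
Theorem \ref{t1} can be read as a lower bound for the degrees of equations. If $X$ contains no line, as is the case for abelian varieties and hyperbolic varieties, then any system of equations for $X$ includes one of degree at least $\lfloor (2N-2)/c\rfloor$.
\end{remark}

\subsection{Subspaces of higher dimension}
For arbitrary $k$, we answer the Question under Serre's condition $S_2$, in degrees at least $5$. Normal varieties and Cohen--Macaulay schemes satisfy $S_2$.

\begin{theorem}\label{t2}
Let $X\subset\PP^N$ be a connected closed subscheme of codimension $c$ which satisfies $S_2$ and is defined as a set by \eqref{eqs}. Assume $d_c\geq 5$. If $k\geq 1$ and
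$$\sum_{i=1}^c\binom{d_i+k}{k}\leq (k+1)(N-k),$$
then $X$ contains a $k$-plane. Moreover, each component of the variety of $k$-planes in $X$ has dimension at least $\delta_k$.
\end{theorem}

By (ii) above, the inequalities in Theorems \ref{t1} and \ref{t2} cannot be weakened, for any choice of degrees.

\begin{remark}
For $k\geq 2$, we do not settle the Question when $X$ fails $S_2$, nor in general when $d_c\leq 4$. Proposition \ref{criterion} below gives a numerical criterion which is valid in all degrees. For instance, it shows that Theorem \ref{t2} also holds for $d_c=4$ and $k\geq 6$. Some further hypothesis is necessary in degree $2$, since a smooth quadric threefold has $\delta_2=0$ and contains no plane.
\end{remark}

\subsection{Strategy of proofs}
A linear space lies on $X$ once sufficiently many of its points do. Requiring one point to lie on $X$ is a condition of codimension $c$, however many equations $X$ has. We therefore study linear maps
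$$\varphi:\CC^{k+1}\to\CC^{N+1}$$
which send finitely many fixed vectors into the affine cone $\hX$ over $X$. Such maps form a linear section of a power of $\hX$. There are always solutions of rank one, and the task is to find an injective solution. We show that the degenerate solutions alone cannot satisfy the Lefschetz theorem.

For $k=1$, this leads to a statement about collinear points with prescribed cross-ratios on several varieties.

\begin{theorem}\label{t3}
Let $X_1,\ldots,X_m\subset\PP^N$ be irreducible closed subvarieties which contain a common curve, and let $t_1,\ldots,t_m\in\PP^1$ be distinct points. If
$$\sum_{i=1}^m\operatorname{codim}X_i\leq 2N-2,$$
there is a linear embedding $\varphi:\PP^1\to\PP^N$ such that $\varphi(t_i)\in X_i$ for all $i$.
\end{theorem}

If all solutions had rank one, their kernels would define a class in $H^2$. The Lefschetz theorem extends this class to a resolution of the ruled join of the $X_i$. A calculation on a product of curves shows that no extension exists.

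For $k\geq 2$, degenerate maps of all ranks intervene. They are handled together by a criterion for complexes of sheaves. Let $U$ and $V$ be finite-dimensional complex vector spaces, and put
$$M=\Hom(U,V),\qquad M_K=\{\varphi\in M:\varphi(K)=0\}\quad\text{for a subspace }K\subset U.$$

\begin{theorem}\label{t4}
Let $w=\dim U\geq 1$. Let $\cK$ be a bounded constructible complex on $M$ whose stalk at the origin satisfies $H^0(\cK_0)\neq 0$. Assume that for each subspace $K\subset U$ of codimension $r\geq 1$,
$$H^i_c(M_K,\cK)=0\quad\text{for } i<r(2w-r).$$
Then $\cK$ has a nonzero stalk at some injective map $\varphi$.
\end{theorem}

We apply Theorem \ref{t4} to a tensor product of pullbacks of a perverse sheaf on $\hX$. Over $M_K$, many of the tensor factors correspond to redundant conditions. The hypotheses $S_2$ and $d_c\geq 5$ serve to control these factors.

Several ingredients have well-known sources. Passing to a linear section of a ruled join is Deligne's approach to the connectedness theorem, see \cite{FL}. The Lefschetz theorems for intersection cohomology and perverse sheaves are due to \cite{GM, BBD}. The topology of the space of injective matrices was used by Bruns and Schw\"anzl \cite{BS} to bound the number of equations of determinantal varieties. The resolution of the degenerate maps in the proof of Theorem \ref{t4} is a form of Vassiliev's construction \cite{V}.

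\section{Lefschetz theorems}

Cohomology is taken with rational coefficients, in the classical topology. Complexes of sheaves are bounded and constructible, and we use the same symbol for a complex and for its restrictions. From \cite{BBD} we need the basic properties of the middle perverse $t$-structure, together with the following facts.
\begin{itemize}
\item[(a)] If $W$ is affine and $\cP[D]$ is perverse on $W$, then $H^i_c(W,\cP)=0$ for $i<D$. This is Artin vanishing, \cite[\S 4.1]{BBD}.
\item[(b)] An external tensor product of perverse sheaves is perverse, \cite[\S 4.2]{BBD}.
\item[(c)] If $g:B\to J$ is a birational morphism of projective varieties and $B$ is smooth, then the intersection complex of $J$ is a direct summand of $Rg_*\QQ[\dim B]$. This follows from the decomposition theorem, \cite[6.2.5]{BBD}.
\end{itemize}

\subsection{Linear sections}
The two lemmas of this section are standard consequences of these facts. We include the proofs, since the exact ranges matter.

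\begin{lemma}\label{artin}
Let $\cP[D]$ be a perverse sheaf on a quasi-projective algebraic set $W$.
\begin{itemize}
\item[(i)] If $W$ is a union of $q\geq 1$ affine open sets, then $H^i_c(W,\cP)=0$ for $i\leq D-q$.
\item[(ii)] If $W$ is affine and $Z\subset W$ is the zero set of $q$ regular functions, then $H^i_c(Z,\cP)=0$ for $i<D-q$.
\end{itemize}
\end{lemma}

\begin{proof}
For $q=1$, part (i) is (a). For $q>1$, write $W=W'\cup W''$, where $W''$ is affine and $W'$ is a union of $q-1$ affine open sets. Then $W'\cap W''$ is also a union of $q-1$ affine open sets. We conclude by induction from the exact sequence
$$H^i_c(W',\cP)\oplus H^i_c(W'',\cP)\to H^i_c(W,\cP)\to H^{i+1}_c(W'\cap W'',\cP).$$
In part (ii), the complement $W\setminus Z$ is a union of $q$ affine open sets. For $i<D-q$, both outer terms of
$$H^i_c(W,\cP)\to H^i_c(Z,\cP)\to H^{i+1}_c(W\setminus Z,\cP)$$
therefore vanish.
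\end{proof}

\subsection{Extension of classes}
No transversality is assumed in the next statement, and the linear section may have excess dimension.

\begin{lemma}\label{extension}
Let $B$ be a smooth connected projective variety of dimension $D$, and let $f$ be a morphism from $B$ to a projective space which is birational onto its image. Let $\Lambda$ be a linear subspace of codimension $q$, and set
$$T=f(B)\cap\Lambda,\qquad \widetilde T=f^{-1}(\Lambda).$$
If $i<D-q$ and $\gamma\in H^i(T)$, then $f^*\gamma\in H^i(\widetilde T)$ is the restriction of a class in $H^i(B)$.
\end{lemma}

\begin{proof}
Let $J$ be the normalization of $f(B)$, let $g:B\to J$ be the induced map, and let $T'\subset J$ be the preimage of $T$. By (c),
$$Rg_*\QQ=\cP\oplus\cR,$$
where $\cP[D]$ is the intersection complex. The fibers of $g$ are connected, so
$$\cH^0(\cP)\oplus\cH^0(\cR)=\QQ_J.$$
The sheaf $\QQ_J$ is indecomposable and $\cH^0(\cP)\neq 0$. Hence $\cR$ lives in degrees $\geq 1$, and $\Hom(\QQ_J,\cR)=0$. The natural map $\QQ_J\to Rg_*\QQ$ thus factors through $\cP$. By proper base change, the pullback from $T'$ to $\widetilde T$ factors as
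$$H^i(T')\to H^i(T',\cP)\to H^i(\widetilde T).$$

Since $J\setminus T'$ is a union of $q$ affine open sets, Lemma \ref{artin}(i) gives $H^{i+1}_c(J\setminus T',\cP)=0$. The image of $\gamma$ in $H^i(T',\cP)$ therefore lifts to $H^i(J,\cP)\subset H^i(B)$. This lift is the required class.
\end{proof}

\section{Lines}

\subsection{Products of curves}
Let $C$ be a smooth connected projective curve with a base point $o$, and write $[m]=\{1,\ldots,m\}$. For $S\subset[m]$, let
$$\Delta_S:C\to C^m$$
be the map whose $i$-th coordinate is the identity for $i\in S$, and is constant with value $o$ for $i\notin S$. For $\beta\in H^2(C^m)$, set
$$\beta(S)=\int_C\Delta_S^*\,\beta.$$

\begin{lemma}\label{quadratic}
For all $\beta\in H^2(C^m)$, we have
$$2\beta([m])=\sum_{i=1}^m\Big(\beta([m])-\beta([m]\setminus\{i\})+\beta(\{i\})\Big).$$
\end{lemma}

\begin{proof}
Each K\"unneth component of $\beta$ involves either one or two factors of $C^m$. Hence there are rational numbers $b_i$ and $b_{ij}=b_{ji}$ such that
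$$\beta(S)=\sum_{i\in S}b_i+\sum_{i,j\in S,\ i<j}b_{ij}.$$
The $i$-th summand in the Lemma equals $2b_i+\sum_{j\neq i}b_{ij}$. Adding over $i$ gives $2\beta([m])$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
After adding copies of $\PP^N$ to the list of varieties, we may assume $m\geq 3$. Write $\PP^N=\PP(V)$ and $\PP^1=\PP(U)$, where $\PP$ denotes the space of one-dimensional subspaces. Choose vectors $u_i\in U$ representing the points $t_i$, and let $c_i=\operatorname{codim}X_i$.

Take projective resolutions $Y_i\to X_i$, and let $L_i\subset V\otimes\mathcal O$ be the pullback of $\mathcal O(-1)$ to $Y_i$. The projective bundle
$$B=\PP(L_1\oplus\cdots\oplus L_m)\to Y_1\times\cdots\times Y_m$$
is smooth of dimension $D=m(N+1)-\sum c_i-1$. The natural morphism
$$f:B\to\PP(V^m)$$
is birational onto the ruled join $\PP(\hX_1\times\cdots\times\hX_m)$. Evaluation at $u_1,\ldots,u_m$ embeds
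$$\Lambda=\PP\Hom(U,V)$$
in $\PP(V^m)$ as a linear subspace of codimension $q=(m-2)(N+1)$. By hypothesis,
\begin{equation}\label{three}
D-q=2N+1-\sum_{i=1}^m c_i\geq 3.
\end{equation}
The linear section of the join is
$$T=\{[\varphi]\in\Lambda:\ \varphi(u_i)\in\hX_i\text{ for all }i\}.$$
We must find a point of $T$ of rank $2$.

Suppose that all points of $T$ have rank $1$. There is then a morphism
$$\kappa:T\to\PP(U),\qquad [\varphi]\mapsto\ker\varphi.$$
Let $\gamma\in H^2(T)$ be the pullback of the point class. By \eqref{three} and Lemma \ref{extension}, there is a class $\alpha\in H^2(B)$ with
\begin{equation}\label{alpha}
\alpha|_{f^{-1}(\Lambda)}=f^*\gamma.
\end{equation}

The fiber product of the $Y_i$ over $\PP^N$ maps onto $\bigcap X_i$, which contains a curve. Hence there are a smooth connected projective curve $C$ and morphisms $C\to Y_i$ which all lift the same nonconstant morphism $C\to\PP^N$. Let $L$ be the pullback of $\mathcal O(-1)$ to $C$, and write
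$$\deg L=-e<0.$$
Let $B_C$ be the pullback of the projective bundle $B$ to $C^m$. Its points are tuples
$$(x_1,\ldots,x_m;\ [z_1:\cdots:z_m]),\qquad x_i\in C,\quad z_i\in L_{x_i}.$$
If $\zeta$ denotes the hyperplane class of $\PP(V^m)$, the pullback of $\alpha$ to $B_C$ has the form
$$a\zeta+\beta,\qquad a\in\QQ,\quad\beta\in H^2(C^m).$$

We evaluate this class on four kinds of curves. For a nonzero functional $\lambda\in U^\vee$ and a nonzero vector $z\in V$, write
$$[\lambda\otimes z]=[\lambda(u_1)z:\cdots:\lambda(u_m)z]\in\Lambda.$$
This is a rank one map with kernel $\ker\lambda$. Let $\lambda_i$ be a nonzero functional which vanishes at $u_i$. All curves below map to $\Lambda$, so the degree of $\alpha$ on them is given by \eqref{alpha}.

\begin{itemize}
\item[(i)] Fix $0\neq z\in L_o$, and consider $(o,\ldots,o;[\lambda\otimes z])$ as $\lambda$ moves in $\PP(U^\vee)$. Both $\gamma$ and $\zeta$ have degree $1$, while $\beta$ has degree $0$. Thus $a=1$.
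\item[(ii)] Fix $\lambda$, and consider $(x,\ldots,x;[\lambda\otimes z])$ with $z\in L_x$, as $x$ moves in $C$. The kernel is constant and $\zeta$ has degree $e$. Thus
$$\beta([m])=-e.$$
\item[(iii)] The $i$-th entry of $\lambda_i\otimes z$ is zero, so it imposes no condition on $x_i$. We may therefore repeat (ii) with $\lambda=\lambda_i$, keeping $x_i=o$ fixed. Thus
$$\beta([m]\setminus\{i\})=-e.$$
\item[(iv)] Fix $0\neq z\in L_o$, keep $x_j=o$ for $j\neq i$, and let $x_i$ move in $C$ over the point $[\lambda_i\otimes z]$. Both $\gamma$ and $\zeta$ have degree $0$. Thus
$$\beta(\{i\})=0.$$
\end{itemize}
Substituting in Lemma \ref{quadratic}, we obtain $-2e=0$. This is a contradiction.\qed

\subsection{Proof of Theorem \ref{t1}}
Let $X_0$ be an irreducible component of $X$ of codimension $c$. The hypothesis gives $2c\leq 2N-2$, so $X_0$ contains a curve. For each $i<c$, choose an irreducible component $H_i$ of the hypersurface $\{F_i=0\}$ which contains $X_0$. We apply Theorem \ref{t3} to the list formed by
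\begin{itemize}
\item $d_c+1$ copies of $X_0$,
\item $d_i-d_c$ copies of $H_i$, for each $i<c$.
\end{itemize}
The codimensions add up to
$$c(d_c+1)+\sum_{i<c}(d_i-d_c)=\sum_{i=1}^c(d_i+1)\leq 2N-2.$$
On the resulting line, $F_i$ vanishes at $d_i+1$ distinct points if $i<c$, and at $d_c+1\geq d_i+1$ distinct points if $i\geq c$. Hence all the $F_i$ vanish on the line.\qed

\section{Subspaces of higher dimension}

We first prove the criterion of Theorem \ref{t4}. We then construct a complex supported on the linear maps with image in $\hX$, and check that the criterion applies to it.

\subsection{Proof of Theorem \ref{t4}}
Assume that the stalks of $\cK$ vanish at all injective maps. Fix a Hermitian metric on $U$. Let $P$ be the set of positive semidefinite Hermitian operators on $U$ of trace $1$. It is compact and convex, of real dimension $w^2-1$. Define
$$Z=\{(\varphi,A)\in M\times P:\ \varphi\circ A=0\},$$
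and pull $\cK$ back to $Z$. The projection $Z\to M$ is proper. Its fiber over $\varphi$ is convex, and is empty exactly when $\varphi$ is injective. By proper base change and the assumption on the stalks,
$$H^i_c(Z,\cK)=H^i_c(M,\cK)\quad\text{for all }i.$$
The hypothesis of the Theorem for $K=0$ now gives
\begin{equation}\label{top}
H^{w^2-1}_c(Z,\cK)=0.
\end{equation}

For $0\leq r\leq w-1$, let $Z_r\subset Z$ be the locally closed set where $A$ has rank $w-r$. Over $Z_0$, the operator $A$ is invertible, so $\varphi=0$. Thus $Z_0$ is open in $Z$ and is a cell of dimension $w^2-1$, and
\begin{equation}\label{cell}
H^{w^2-1}_c(Z_0,\cK)\cong H^0(\cK_0)\neq 0.
\end{equation}

Let $r\geq 1$, and let $G_r$ be the Grassmannian of subspaces of $U$ of codimension $r$. Replacing $A$ by its image, we obtain maps
$$Z_r\to Z'_r=\{(\varphi,K)\in M\times G_r:\ \varphi\in M_K\}\to G_r.$$
The fibers of the second map are the spaces $M_K$. By the hypothesis and the Leray spectral sequence with compact supports,
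$$H^i_c(Z'_r,\cK)=0\quad\text{for }i<r(2w-r).$$
The first map is a fiber bundle. Its fiber consists of the positive definite operators of trace $1$ on $K$, and is an open cell of dimension $(w-r)^2-1$. This bundle is orientable, since it is pulled back from the simply connected space $G_r$. Consequently,
$$H^i_c(Z_r,\cK)=0\quad\text{for }i<r(2w-r)+(w-r)^2-1=w^2-1.$$

The closed set $Z\setminus Z_0$ is stratified by $Z_1,\ldots,Z_{w-1}$, so $H^{w^2-2}_c(Z\setminus Z_0,\cK)=0$. It follows that
$$H^{w^2-1}_c(Z_0,\cK)\to H^{w^2-1}_c(Z,\cK)$$
is injective. This contradicts \eqref{top} and \eqref{cell}.\qed

\subsection{A perverse sheaf on the cone}
For the rest of the paper, $X\subset\PP(V)$ is a connected closed subscheme of dimension $n\geq 1$ which satisfies $S_2$. We use Hartshorne's connectedness theorem \cite{H1}: the spectrum of an $S_2$ local ring cannot be disconnected by removing a closed subset of codimension at least $2$. The theorem also applies to the analytic local rings of $X$, which are again $S_2$. Thus $X$ has pure dimension, and removing a closed algebraic subset of codimension at least $2$ disconnects $X$ neither locally nor globally in the classical topology.

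\begin{lemma}\label{cone}
There is a distinguished triangle
\begin{equation}\label{triangle}
\QQ_{\hX}\to\cA\to\cB\to\QQ_{\hX}[1]
\end{equation}
on the affine cone $\hX\subset V$, such that $\cA[n+1]$ is perverse and $\cB$ lives in degrees $\geq 1$.
\end{lemma}

\begin{proof}
Since $\dim\hX=n+1$, the complex $\QQ_{\hX}[n+1]$ lies in perverse degrees $\leq 0$. It therefore maps to its perverse cohomology in degree $0$, which we denote by $\cA[n+1]$. This defines the triangle. We must show that $\cA$ lives in degrees $\geq 0$, and that $\QQ_{\hX}\to\cH^0(\cA)$ is an isomorphism.

Choose a Whitney stratification of $X$, and let $\Sigma$ be the union of the strata of codimension at least $2$. The complex $\QQ[n]$ is perverse on $X\setminus\Sigma$. Indeed, the only condition to check is that $\QQ$ has no nonzero local sections supported on a stratum of codimension $1$, and this holds because $X$ has pure dimension.

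Let $\widehat\Sigma\subset\hX$ be the union of the vertex and the cone over $\Sigma$, so that $\dim\widehat\Sigma\leq n-1$. Write $\iota$ for its inclusion and $j$ for the inclusion of its complement. This complement is a $\CC^*$-bundle over $X\setminus\Sigma$, so $\QQ[n+1]$ is perverse there and $j^*\cA=\QQ$. The complex $\iota^!\cA[n+1]$ lies in perverse degrees $\geq 0$, hence in ordinary degrees $\geq-(n-1)$. Thus $\iota^!\cA$ lives in degrees $\geq 2$. From the triangle
$$\iota_*\iota^!\cA\to\cA\to Rj_*\QQ\to\iota_*\iota^!\cA[1],$$
we see that $\cA$ lives in degrees $\geq 0$ and that $\cH^0(\cA)=j_*\QQ$.

Finally, $\QQ_{\hX}\to j_*\QQ$ is an isomorphism. Away from the vertex, this holds because $\Sigma$ does not disconnect $X$ locally. At the vertex, it holds because $X\setminus\Sigma$ is connected.
\end{proof}

\subsection{Vanishing results}
Let $w=k+1$, $U=\CC^w$, $M=\Hom(U,V)$ and $d=d_c$. The $k$-planes in $X$ are the projectivized images of the injective maps in the closed set
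$$T=\{\varphi\in M:\ \varphi(U)\subset\hX\}.$$
Choose vectors $u_1,\ldots,u_m\in U$ whose $d$-th powers form a basis of $\operatorname{Sym}^dU$. We have evaluation maps
$$\ev_i:T\to\hX,\qquad\varphi\mapsto\varphi(u_i).$$
For $S\subset[m]$, define the complex
$$\cK_S=\bigotimes_{i\in S}\ev_i^*\cA$$
on $T$. Let $\cK$ be the extension of $\cK_{[m]}$ by zero to $M$. By Lemma \ref{cone},
\begin{equation}\label{origin}
H^0(\cK_0)=\QQ.
\end{equation}
For $1\leq r\leq w$, set
$$e_r=r(N+1)-\sum_{a=1}^c\binom{d_a+r-1}{r-1},\qquad\rho_r=r(2w-r).$$
Note that $e_w-\rho_w=\delta_k$.

Fix a subspace $K\subset U$ of codimension $r\geq 1$. Let $Q=U/K$ and $T_K=T\cap M_K$, and write $\bar u_i$ for the image of $u_i$ in $Q$. The powers $\bar u_i^{\,d}$ span $\operatorname{Sym}^dQ$. Choose $I\subset[m]$ so that those with $i\in I$ form a basis.

\begin{lemma}\label{few}
For each $J\subset[m]\setminus I$, we have
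$$H^i_c(T_K,\cK_{I\cup J})=0\quad\text{for }i<e_r-c|J|.$$
Moreover, all irreducible components of $T_K$ have dimension at least $e_r$.
\end{lemma}

\begin{proof}
Put $S=I\cup J$ and $b_a=\binom{d_a+r-1}{r-1}$, so that $|I|=b_c$. The vectors $\bar u_i$ with $i\in I$ are nonzero and span $Q$. Evaluation therefore embeds $M_K=\Hom(Q,V)$ in $V^S$ as a linear subspace of codimension $(|S|-r)(N+1)$. Under this embedding,
$$T_K\subset M_K\cap\hX^S.$$

We count the further equations needed to cut out $T_K$. Let $\varphi\in M_K\cap\hX^S$. Each form $F_a\circ\varphi$ on $Q$ vanishes at the $\bar u_i$ with $i\in I$. Evaluation at these vectors is bijective on forms of degree $d$. Multiplying by powers of a linear form which is nonzero at all of them, we see that evaluation is injective in degrees $\leq d$ and surjective in degrees $\geq d$. Hence $F_a\circ\varphi=0$ for $a\geq c$. For $a<c$, the form $F_a\circ\varphi$ lies in a fixed vector space of dimension $b_a-b_c$.

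It follows that $T_K$ is the zero set of
$$q=(|S|-r)(N+1)+\sum_{a<c}(b_a-b_c)$$
regular functions on $\hX^S$. The latter is affine, of pure dimension $D=|S|(N+1-c)$. Since $|S|=b_c+|J|$, we find
$$D-q=e_r-c|J|.$$
The complex $\cK_S$ on $T_K$ is the restriction of the external power $\cA^{\boxtimes S}$, and $\cA^{\boxtimes S}[D]$ is perverse by (b). The vanishing follows from Lemma \ref{artin}(ii). The dimension bound follows from the same count of equations, with $J=\emptyset$.
\end{proof}

When $K\neq 0$, Lemma \ref{few} cannot usefully be applied to the full set $J=[m]\setminus I$, since each redundant factor lowers the bound by $c$. However, only a few of these factors can contribute at the same time to a given cohomological degree.

\begin{lemma}\label{all}
If $e_r\geq\rho_r+c(\rho_r-1)$, then $H^i_c(M_K,\cK)=0$ for $i<\rho_r$.
\end{lemma}

\begin{proof}
Apply the triangle \eqref{triangle} to each factor of $\cK$ with index outside $I$. This presents $\cK|_{T_K}$ as an iterated extension of the complexes
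$$\cE_J=\cK_I\otimes\bigotimes_{j\in J}\ev_j^*\cB,\qquad J\subset[m]\setminus I.$$
It suffices to show that $H^i_c(T_K,\cE_J)=0$ for all $J$ and all $i<\rho_r$.

The complex $\cA$ lives in degrees $\geq 0$, and $\cB$ lives in degrees $\geq 1$. Thus $\cE_J$ lives in degrees $\geq|J|$, which settles the case $|J|\geq\rho_r$.

Assume now $|J|\leq\rho_r-1$. By \eqref{triangle}, $\cB$ is an extension of $\QQ[1]$ by $\cA$. Hence $\cE_J$ is an iterated extension of the complexes
$$\cK_{I\cup J'}\big[\,|J|-|J'|\,\big],\qquad J'\subset J.$$
By Lemma \ref{few}, their compactly supported cohomology on $T_K$ vanishes in all degrees below
$$e_r-c|J'|-(|J|-|J'|).$$
This number is at least $e_r-c|J|\geq e_r-c(\rho_r-1)\geq\rho_r$.
\end{proof}

We arrive at a criterion with no restriction on the degrees.

\begin{proposition}\label{criterion}
Let $X\subset\PP^N$ be a connected $S_2$ closed subscheme of positive dimension, defined as a set by \eqref{eqs}. Assume that $\delta_k\geq 0$ and
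\begin{equation}\label{slack}
e_r\geq\rho_r+c(\rho_r-1)\quad\text{for }1\leq r\leq k.
\end{equation}
Then the variety of $k$-planes in $X$ is nonempty, and each of its components has dimension at least $\delta_k$.
\end{proposition}

\begin{proof}
We check the hypotheses of Theorem \ref{t4} for $\cK$. The condition at the origin is \eqref{origin}. For subspaces $K$ of codimension $1\leq r\leq k$, the required vanishing is Lemma \ref{all}. For $K=0$, we have $I=[m]$, and Lemma \ref{few} gives vanishing in all degrees below $e_w=\rho_w+\delta_k\geq\rho_w$.

Thus $T$ contains an injective map. The injective maps in $T$ form a principal $\mathrm{GL}(U)$-bundle over the variety of $k$-planes in $X$. By Lemma \ref{few}, the components of this variety have dimension at least $e_w-w^2=\delta_k$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
For an integer $d\geq 2$, set
$$g_d(t)=\frac1t\binom{d+t-1}{t-1}=\frac{(t+1)(t+2)\cdots(t+d-1)}{d!}.$$
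The hypothesis $\delta_k\geq 0$ reads
\begin{equation}\label{hyp}
N+1\geq w+\sum_{a=1}^c g_{d_a}(w).
\end{equation}
We have $g_d(1)=1$ and
$$g_d(t+1)-g_d(t)=\frac{(d-1)\,(t+2)\cdots(t+d-1)}{d!}.$$
Replacing $d$ by $d+1$ multiplies this difference by $d(t+d)/(d^2-1)>1$. Hence, for $d\geq 5$ and $t\geq 1$,
\begin{equation}\label{increment}
g_d(t+1)-g_d(t)\geq\frac{(t+2)(t+3)(t+4)}{30}\geq 2.
\end{equation}
In particular $g_{d_a}(w)\geq 2k+1$ for $a\leq c$, and \eqref{hyp} gives $n=N-c\geq 2k$.

The dimension bound in Theorem \ref{t2} follows from Lemma \ref{few}, as in the proof of Proposition \ref{criterion}. It remains to prove existence. For $k=1$, this is Theorem \ref{t1}. For $c=1$, the set $X$ is a hypersurface of degree at most $d_1$, and the result of \cite{DM} recalled in the Introduction applies. We may therefore assume $k\geq 2$ and $c\geq 2$, and we verify \eqref{slack}.

After division by $r$, condition \eqref{slack} becomes
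$$N+1-\sum_{a=1}^c g_{d_a}(r)\geq(2w-r)+c\Big(2w-r-\frac1r\Big).$$
In view of \eqref{hyp} and $c\geq 2$, it is enough to show
\begin{equation}\label{final}
g_d(w)-g_d(r)\geq 2w-r-\frac1r+\frac{w-r}{2}\qquad\text{for }d\geq 5,\ \ 1\leq r\leq k.
\end{equation}
For $r=k$, the right hand side is $k+\frac52-\frac1k$. By \eqref{increment}, the left hand side is at least $4$ when $k=2$, and at least $\frac75(k+2)\geq k+4$ when $k\geq 3$. So \eqref{final} holds for $r=k$. Each time $r$ decreases by $1$, the right hand side increases by less than $\frac32$, while the left hand side increases by at least $2$. This proves \eqref{final}, and Proposition \ref{criterion} completes the argument.\qed

\begin{remark}
For $d=4$, the difference in \eqref{increment} equals $(t+2)(t+3)/8$. It is at least $\frac32$ for all $t\geq 1$, and at least $t+3$ for $t\geq 6$. The same proof therefore gives Theorem \ref{t2} for $d_c=4$ and $k\geq 6$.
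\end{remark}

\end{document}
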